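# Coarsely universal spaces with separable iterated duals, and stable metrics on reflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalton proved that a Banach space which coarsely contains $c_0$ has some nonseparable iterated dual. Braga, Lancien, Petitjean and Procházka asked whether one fixed iterated dual must be nonseparable. We answer no. For every $n\ge1$ there is a Banach space with separable $n$-th dual into which every separable metric space embeds uniformly and with coarse Lipschitz distortion at most $n+1$. This constant is optimal, and for $c_0$ the optimal constant is $2\lfloor n/2\rfloor+1$. Both bounds come from plegma pairs. We also show that every separable reflexive space coarsely embeds into a stable metric space, answering a question of Kalton.

## 1. Introduction

Banach spaces are real, and $X^{(n)}$ is the $n$-th dual of $X$. A map $f$ between metric spaces is a *coarse embedding* if
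$$\rho_1(d(x,y))\le d(f(x),f(y))\le\rho_2(d(x,y))$$
for real-valued nondecreasing functions with $\rho_1(t)\to\infty$. It is a *coarse Lipschitz embedding* if we can take $\rho_1(t)=at-b$ and $\rho_2(t)=Lt+b$ with $a>0$. The infimum of $L/a$ is its *coarse Lipschitz distortion*. A *uniform embedding* is a uniform homeomorphism onto its image.

### Iterated duals

Every separable metric space embeds bi-Lipschitzly into $c_0$ [A]. Kalton [K2, Theorem 3.6] proved that $c_0$ embeds neither coarsely nor uniformly into a space all of whose iterated duals are separable. This led to the following question.

**Problem 1** [BLPP, Problem 1.1]. Is there an $n$ such that $X^{(n)}$ is nonseparable whenever $c_0$ coarsely embeds into $X$?

The best previous results are these.

* For targets with separable dual, the optimal universal distortion is $2$. The upper bound is due to Kalton and Lancien [KL], and the lower bound to Procházka and Sánchez-González [PS].
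* Sarı [S] recently proved that $c_0$ coarse Lipschitz embeds into a separable dual space, with optimal distortion $2$. This settled Problems 1.2 and 1.3 of [BLPP].

Sarı's target contains $\ell_1$, so its first dual is already nonseparable. To our knowledge, Problem 1 remained open even for $n=2$. We settle it for every $n$, with exact constants.

**Theorem A.** Let $n\ge2$ and let $M$ be a separable metric space. There are a Banach space $X$ with $X^{(n)}$ separable and a map $f:M\to X$ such that
$$\frac{d(x,y)}{n+1}\le\|f(x)-f(y)\|\le\max\{d(x,y),\sqrt{d(x,y)}\}\qquad(x,y\in M).$$
If $M=c_0$ and $n$ is odd, then $n+1$ can be replaced by $n$.

The map $f$ is both a uniform and a coarse Lipschitz embedding. Since $C[0,1]$ contains every separable metric space isometrically, one space $X$ serves for all $M$.

**Theorem B.** Let $n\ge1$. There is a bounded countable metric space $\Gamma_n$, with integer distances, such that every bi-Lipschitz embedding of $\Gamma_n$ into a Banach space with separable $n$-th dual has distortion at least $n+1$. For even $n$ one can take $\Gamma_n\subset c_0$.

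**Corollary.** For $n\ge1$, the least coarse Lipschitz distortion of an embedding into a Banach space with separable $n$-th dual is
$$n+1\ \text{ for } C[0,1],\qquad\qquad 2\lfloor n/2\rfloor+1\ \text{ for } c_0.$$

*Proof.* The upper bounds follow from Theorem A, or from [KL] and the identity map when $n=1$. Suppose that $f$ is defined on a Banach space and has coarse Lipschitz distortion less than $D$. For large $t$, the map $x\mapsto f(tx)$ has bi-Lipschitz distortion less than $D$ on every $1$-separated set. Now apply Theorem B. For $c_0$ and odd $n\ge3$, apply it with $n-1$. ∎

### Stable metrics

A real function $F(x,y)$ on pairs of points of a metric space, bounded on bounded sets, is *stable* if
$$\lim_{i,\mathcal U}\lim_{j,\mathcal V}F(x_i,y_j)=\lim_{j,\mathcal V}\lim_{i,\mathcal U}F(x_i,y_j)$$
for all bounded sequences and free ultrafilters. A metric space is stable if its metric is. Kalton [K2, Theorem 2.1] proved that stable metric spaces embed coarsely and uniformly into reflexive spaces. He asked about the converse.

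**Problem 2** ([K2, §6]; see also [BS, Problem 1.5] and [BSZ]). Does every (separable) reflexive space embed coarsely, or uniformly, into a stable metric space?

The answer is negative if the target must be a superstable Banach space [R, BS]. The invariant called upper stability was proposed to distinguish the two classes, but it does not do so [BSZ].

**Theorem C.** Let $X$ be a separable reflexive space.

1. There is a stable metric $\rho$ on $X$ with
$$\log(1+\|x-y\|)\le\rho(x,y)\le\log(1+\|x-y\|)+\log9.$$
2. If $X$ is superreflexive or has an unconditional basis, then for some $\alpha\in(0,1]$ the metric $\|x-y\|^\alpha$ is bi-Lipschitz equivalent to a stable metric.

Part 1 settles the coarse question for separable spaces. Passing to a countable net and using Kalton's theorem, we conclude that *a separable metric space coarsely embeds into a reflexive space if and only if it coarsely embeds into a stable metric space*. Part 2 answers the uniform question for two large classes, one of which contains Tsirelson's space. We do not settle the uniform question in general, nor the nonseparable case.

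### Method

Argyros, Kanellopoulos and Tyros [AKT] study vectors indexed by finite subsets of $\mathbb N$ by testing them along *plegma* families. Two sets of equal size form a plegma pair if $s_1<t_1<s_2<t_2<\cdots$. Such pairs are also edges of Kalton's interlacing graphs [K2]. A central observation of [AKT, §3.2] is that plegma paths detect the order of a family: moving a $k$-set entirely past itself takes $k$ steps.

We use this mechanism to count dualizations. Passing to a dual removes one entry of a plegma pair, so a function supported on sufficiently long plegma pairs stays separable through $n$ dualizations (Lemma 3). This gives Theorem A. Limits along plegma pairs and the plegma path estimate give Theorem B.

Theorem C needs only double limits. It shares with Theorem A the classical formula $\sup_i\min(\text{increasing},\text{decreasing})$ for inserting a function between semicontinuous bounds. Kalton used that device for Lipschitz maps in [K3].

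## 2. Kernels and iterated duals

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. A *kernel* is a bounded function $K:A\times B\to\mathbb R$. Its *rows* are the vectors $K(a,\cdot)\in\ell_\infty(B)$. Its *derivative* is the kernel
$$K':B^{\mathbb N}\times A\to\mathbb R,\qquad K'(\beta,a)=\lim_{i,\mathcal U}K(a,\beta(i)).$$
Write $K\in\mathcal S_0$ if the set of rows is norm separable. For $n\ge1$, write $K\in\mathcal S_n$ if $K\in\mathcal S_0$ and $K'\in\mathcal S_{n-1}$. Call $K$ *compact* if its set of rows is totally bounded. A bounded function of only one of the variables is compact.

**Lemma 1.**

(a) $\mathcal S_n$ is closed under uniform limits, continuous functions of finitely many kernels, and substitutions $K(u(a),v(b))$ with arbitrary maps $u,v$.

(b) If $Y^{(n)}$ is separable and $u:A\to Y$, $v:B\to Y^*$ are bounded, then $\langle v(b),u(a)\rangle\in\mathcal S_n$.

(c) Compact kernels belong to every $\mathcal S_n$.

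(d) If $p_a$ and $q_b$ are uniformly bounded nonincreasing null sequences, then $\|p_a-q_b\|_\infty$ belongs to every $\mathcal S_n$.

*Proof.* (a) These operations preserve $\mathcal S_0$ and commute with derivation.

(b) The kernel is in $\mathcal S_0$ because $Y$ is separable. Its derivative is $\langle u(a),w^*\text{-}\lim_{\mathcal U}v(\beta(i))\rangle$, which has the same form with $Y^*$ in place of $Y$. Use induction.

(c) A compact kernel is a uniform limit of kernels with finitely many distinct rows. These have the form (b) with $Y$ finite-dimensional.

(d) All iterated duals of James's space are separable. Its summing vectors and coordinate functionals are bounded. By (b) and (a), the kernels $1_{u(a)>v(b)}$ and $1_{u(a)<v(b)}$ therefore belong to $\mathcal S_n$ for all functions $u,v$ with nonnegative integer values.

Round all entries of $p_a,q_b$ down to multiples of $\varepsilon$, obtaining $\tilde p_a,\tilde q_b$. Put $u_k(a)=\#\{i:p_a(i)\ge k\varepsilon\}$, and define $v_k(b)$ likewise. Only finitely many $k$ matter, and
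$$\sup_i(\tilde p_a(i)-\tilde q_b(i))=\varepsilon\max\big(\{0\}\cup\{k-l+1:1\le l\le k,\ u_k(a)>v_l(b)\}\big).$$
Together with the symmetric formula, this gives $\|\tilde p_a-\tilde q_b\|_\infty\in\mathcal S_n$. Let $\varepsilon\to0$. ∎

By (a) and (c), restriction to a subproduct and extension by zero from a subproduct also preserve $\mathcal S_n$.

**Proposition 2.** Let $K\in\mathcal S_n$ with $|K|\le1$. There is a linear subspace $X\subset\ell_\infty(B)$ with a complete norm $\|\cdot\|_X\ge\|\cdot\|_\infty$ such that $X^{(n)}$ is separable and every row of $K$ lies in the unit ball of $X$.

*Proof.* For an operator $T$, write $[T]$ for the image of the closed unit ball.

*Step 1: domination.* Say that $T$ *dominates* $S$ in either of the following situations.

* They have the same target $Z$, and for each $\varepsilon>0$ there is $C$ with $[S]\subset\overline{C[T]+\varepsilon\operatorname{ball}(Z)}$.
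* They have the same domain, and for each $\varepsilon>0$ there is $C$ with $\|Su\|\le C\|Tu\|+\varepsilon\|u\|$ for all $u$.

By the Hahn–Banach theorem, each relation implies the other for the adjoints.

If $T$ has separable range, then so does $S$. In the first situation this is clear. In the second, choose a countable subset $Q$ of the unit ball with $T(Q)$ dense in $[T]$. Then every point of $[S]$ is within $3\varepsilon$ of $S(Q)$, for every $\varepsilon$. Hence:

$$T\text{ dominates }S\text{ and }T^{(n)}\text{ has separable range}\ \Longrightarrow\ S^{(n)}\text{ has separable range}.\tag{1}$$

*Step 2: the operator of the kernel.* Let $T_K:\ell_1(A)\to\ell_\infty(B)$ send the unit vectors to the rows. We show by induction that $T_K^{(n)}$ has separable range whenever $K\in\mathcal S_n$. The case $n=0$ is clear.

Let $n\ge1$, and let $G\subset\ell_\infty(A)$ be the weak\* closure of the set of columns of $K$. Every $g\in G$ satisfies
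$$|g(a)-g(a')|\le\|K(a,\cdot)-K(a',\cdot)\|_\infty.$$
Since $K\in\mathcal S_0$, countably many coordinates separate the points of $G$. So $G$ is weak\* compact and metrizable. It is therefore exactly the set of rows of $K'$, and so it is norm separable.

By Hahn–Banach, $[T_K^*]$ is the weak\* closed convex hull of $G\cup-G$. Each of its points is the weak\* barycentre of a Radon probability on $G\cup-G$. This set is norm separable and closed balls are weak\* closed, so its identity map is Bochner integrable. The barycentre thus lies in the norm closed convex hull.

This shows $[T_K^*]\subset\overline{[T_{K'}]}$. Apply (1) and the induction hypothesis for $K'$.

*Step 3: factorization.* We use the construction of [DFJP]; compare [H]. Let $Z=\ell_\infty(B)$. Let $Z_k$ be $Z$ with the equivalent norm $\|\cdot\|_k$ given by the gauge of $2^k[T_K]+2^{-k}\operatorname{ball}(Z)$. Put
$$X=\Big\{z\in Z:\ |||z|||^2=\sum_{k\ge1}\|z\|_k^2<\infty\Big\}.$$
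Every row has $|||\cdot|||\le1$. The inclusion $j:X\to Z$ is dominated by $T_K$, so $j^{(n)}$ has separable range.

The diagonal map $\Delta$ is an isometry of $X$ onto a closed subspace of $E=(\sum Z_k)_{\ell_2}$, and $E^{(n)}=(\sum Z_k^{(n)})_{\ell_2}$. For even $n$, the map $\Delta^{(n)}$ is an isometric embedding, and each of its coordinates is $j^{(n)}$. For odd $n$, it maps $E^{(n)}$ onto $X^{(n)}$ and equals $j^{(n)}$ on each summand. In both cases $X^{(n)}$ is separable. Finally, give $X$ the equivalent norm $\max\{|||z|||,\|z\|_\infty\}$. ∎

## 3. The plegma lemma

**Lemma 3.** Let $K$ be a kernel on $A\times B$. Let $N_0,\dots,N_n$ be $\mathbb N$-valued functions, where $N_j$ depends only on $a\in A$ for even $j$ and only on $b\in B$ for odd $j$. Suppose that

(i) $N_n\le N_{n-1}\le\dots\le N_0$ wherever $K\ne0$;

(ii) $K_m:=K\cdot1_{\{N_n\le m\}}$ belongs to $\mathcal S_n$ for every $m$.

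Then $K\in\mathcal S_n$.

Condition (i) says that the tuples $(\dots,N_2(a),N_0(a))$ and $(\dots,N_3(b),N_1(b))$ interlace as in a plegma pair, with ties allowed.

*Proof.* Row $a$ of $K$ equals row $a$ of $K_m$ for $m=N_0(a)$. So the rows of $K$ lie in a countable union of separable sets, and $K\in\mathcal S_0$. This settles $n=0$.

Let $n\ge1$. For odd $j$ and $\beta\in B^{\mathbb N}$, put $N_j(\beta)=\lim_{\mathcal U}N_j(\beta(i))$ if this limit is finite, and $N_j(\beta)=1$ otherwise.

Suppose $K'(\beta,a)\ne0$. For $\mathcal U$-almost all $i$ we have $K(a,\beta(i))\ne0$, and hence $N_j(\beta(i))\le N_0(a)$ for all odd $j$. Thus $N_j(\beta(i))=N_j(\beta)$ for $\mathcal U$-almost all $i$. It follows that, at $(\beta,a)$,
$$N_n\le\dots\le N_1\qquad\text{and}\qquad (K_m)'=K'\cdot1_{\{N_n\le m\}}.$$
The last identity also holds where $K'=0$, because $|K_m|\le|K|$.

So $K'$ satisfies the hypotheses for $n-1$, with the functions $N_1,\dots,N_n$. By induction, $K'\in\mathcal S_{n-1}$. ∎

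## 4. Proof of Theorem A

We treat three cases together.

* **(E)** $n$ is even and $D=n+1$.
* **(O)** $n$ is odd and $D=n+1$.
* **(C)** $n$ is odd, $M=c_0$ and $D=n$.

In each case $D\ge3$.

### Profiles

In cases (E) and (O), fix a dense sequence $(a_k)$ in $M$ and put $p_x(i)=\min_{k\le i}d(x,a_k)$. In case (C), put $p_x(i)=\sup_{k\ge i}|x_k|$.

In all cases $p_x$ is a nonincreasing null sequence, and $\|p_x-p_y\|_\infty\le d(x,y)$. The number $|x|:=p_x(1)$ is the distance from $x$ to a base point. For $t>0$ let
$$\nu_t(x)=\min\{i:p_x(i)\le t\}.$$
This is nonincreasing in $t$, and
$$\|p_x-p_y\|_\infty\le s\ \Longrightarrow\ \nu_{t+s}(y)\le\nu_t(x).\tag{2}$$

### Separating functions

For each two-point subset $b=\{y,z\}$ of $M$, put $c=c_b=d(y,z)/(2D)$. We fix a labelling of its points and construct a $1$-Lipschitz function $\psi_b$ with
$$\psi_b(y)\ge c,\qquad\psi_b(z)\le-c.\tag{3}$$

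**(E)** Label the points arbitrarily. Let $g(x)=Dc-d(x,y)$ and
$$l_i(x)=\max_{k\le i}\big(g(a_k)-d(x,a_k)\big),\qquad u_i(x)=\min_{k\le i}\big(g(a_k)+d(x,a_k)\big).$$
Then $l_i\le g\le u_i$, the functions $u_i$ decrease, and $u_i(x)-l_i(x)\le2p_x(i)$. Put
$$\psi_b=\sup_i\min\{l_i+nc,\ u_i-nc\},$$
and let $\psi_b^m$ be the maximum of the first $m$ terms. If $m\ge\nu_{nc}(x)$, the $m$-th term at $x$ equals $u_m(x)-nc$ and dominates all later terms. Hence
$$\psi_b(x)=\psi_b^m(x)\quad\text{whenever }m\ge\nu_{nc}(x).\tag{4}$$
It also follows that $|\psi_b-g|\le nc$. Since $g(y)=Dc$ and $g(z)=-Dc$, we get (3).

**(O)** Label the points so that $k_b:=\nu_{nc}(y)\le\nu_{nc}(z)$, and put
$$\psi_b(x)=Dc-d(x,a_{k_b}).$$
We have $d(y,a_{k_b})\le nc$, so $d(z,a_{k_b})\ge(n+2)c$. This gives (3).

**(C)** Choose the labelling and a coordinate $k=k_b$ with $y_k-z_k=2nc$. Put
$$\psi_b(x)=\operatorname{sgn}(x_k)\big(|x_k|-(n-1)c\big)_+-\tfrac12(y_k+z_k).$$
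The first term is within $(n-1)c$ of $x_k$, so (3) holds.

### Localization

Define
$$\varphi_b(x)=\min\{\psi_b(x),\,c-\|p_x-p_y\|_\infty\}_+-\min\{-\psi_b(x),\,c-\|p_x-p_z\|_\infty\}_+.\tag{5}$$
This is $\psi_b(x)$ truncated to the interval
$$\big[-(c-\|p_x-p_z\|_\infty)_+,\ (c-\|p_x-p_y\|_\infty)_+\big].$$
So $\varphi_b$ is $1$-Lipschitz, with $\varphi_b(y)=c$ and $\varphi_b(z)=-c$.

Put $r_b=(|y|+|z|)/2$. Then $r_b\ge Dc\ge3c$. For $q\in\mathbb Z$ let
$$B_q=\{b:\ \big||y|-|z|\big|<2c_b,\ \ 2^q\le r_b<2^{q+1}\},$$
$$M_q=\{x:\ 2^q/3<|x|<10\cdot2^q/3\}.$$
We discard those $q$ for which $B_q$ is empty.

If $b\in B_q$ and $\varphi_b(x)\ne0$, then $|x|$ is within $c$ of $|y|$ or of $|z|$. Hence $\big||x|-r_b\big|<2c\le2r_b/3$, and $x\in M_q$. Each point belongs to at most four of the sets $M_q$.

**Claim.** The kernel $\varphi_b(x)$ on $M\times B_q$ belongs to $\mathcal S_n$.

*Proof.* It suffices to work on $M_q\times B_q$, where all quantities in (5) are bounded. We treat the two terms of (5) separately. Let $(\sigma,w_b)$ be $(1,y)$ for the first term and $(-1,z)$ for the second.

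Fix $\delta>0$. Replace the explicit $c$ in the term by $\delta\lfloor c_b/\delta\rfloor-\delta$, leaving $\psi_b$ unchanged. This changes the term by at most $2\delta$, and the rounded number takes finitely many values.

For fixed $\gamma>0$ and a kernel $\chi$ on $M_q\times\{b\in B_q:c_b\ge\gamma\}$, write
$$K[\chi](x,b)=\min\{\sigma\chi(x,b),\ \gamma-\delta-\|p_x-p_{w_b}\|_\infty\}_+.$$
By Lemma 1, it suffices to prove $K[\psi]\in\mathcal S_n$, where $\psi(x,b)=\psi_b(x)$. The same lemma shows that $K[\chi]\in\mathcal S_n$ whenever $\chi$ is compact.

Put $N_0=\nu_\delta(x)$. For $1\le j\le n$, put $N_j=\nu_{j\gamma}(x)$ if $j$ is even and $N_j=\nu_{j\gamma}(w_b)$ if $j$ is odd. By (2), for every $\chi$,
$$K[\chi]\ne0\ \Longrightarrow\ N_n\le\dots\le N_0.\tag{6}$$

**(E)** Here $N_n\ge\nu_{nc_b}(x)$. By (4), $\psi=\psi^m$ on $\{N_n\le m\}$. The kernel $\psi^m$ is compact, because $M_q$ is bounded and
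$$|\psi^m_b(x)-\psi^m_b(x')|\le\max_{k\le m}|d(x,a_k)-d(x',a_k)|.$$
So $K[\psi]\,1_{\{N_n\le m\}}=K[\psi^m]\,1_{\{N_n\le m\}}$ belongs to $\mathcal S_n$, and Lemma 3 applies.

**(O)** Here $N_n\ge\nu_{nc_b}(w_b)\ge k_b$, for either choice of $w_b$. So $\psi$ agrees on $\{N_n\le m\}$ with $\psi\,1_{\{k_b\le m\}}$. This kernel is compact by the same estimate, and Lemma 3 applies.

**(C)** The kernel $\chi(x,b)=-(y_{k_b}+z_{k_b})/2$ depends only on $b$, so $K[\chi]\in\mathcal S_n$. We apply Lemma 3 to $K[\psi]-K[\chi]$, with $k_b$ in place of $N_n$.

Where this difference is nonzero, the inequalities in (6) hold and $|x_{k_b}|>(n-1)c_b\ge(n-1)\gamma$. Hence $k_b<N_{n-1}$, which gives (i). The kernel $\psi\,1_{\{k_b\le m\}}$ is compact, since its rows depend in a Lipschitz way on $(x_1,\dots,x_m)$. This gives (ii). ∎

### The embedding

Let $\omega(t)=\max\{t,\sqrt t\}$. For $x\ne x'$ and $b\in B_q$, put
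$$H_q((x,x'),b)=\frac{\varphi_b(x)-\varphi_b(x')}{\omega(d(x,x'))}.$$
Then $|H_q|\le\min\{1,\sqrt{d(x,x')}\}$. By the Claim and Lemma 1, the kernels $H_q\,1_{\{d(x,x')\ge\eta\}}$ belong to $\mathcal S_n$ for $\eta>0$. They converge uniformly to $H_q$ as $\eta\to0$, so $H_q\in\mathcal S_n$.

Let $X_q\subset\ell_\infty(B_q)$ be given by Proposition 2 for $H_q$. The map $f_q(x)=(\varphi_b(x))_{b\in B_q}$ vanishes off $M_q$, and in particular at the base point. It therefore takes values in $X_q$, and
$$\|f_q(x)-f_q(x')\|_\infty\le\|f_q(x)-f_q(x')\|_{X_q}\le\omega(d(x,x')).$$

Let $X=\mathbb R\oplus(\sum_qX_q)_{\ell_2}$, with the equivalent norm
$$\|(t,(\xi_q))\|=\max\Big\{|t|,\ \sup_q\|\xi_q\|,\ \Big(\tfrac18\sum_q\|\xi_q\|^2\Big)^{1/2}\Big\}.$$
Then $X^{(n)}$ is separable. Put $f(x)=(|x|,(f_q(x))_q)$.

Take $b=\{y,z\}$. At most eight of the vectors $f_q(y)-f_q(z)$ are nonzero, so $\|f(y)-f(z)\|\le\omega(d(y,z))$. For the lower bound, either $\big||y|-|z|\big|\ge2c_b$, or $b$ belongs to some $B_q$ and $\varphi_b(y)-\varphi_b(z)=2c_b$. In both cases
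$$\|f(y)-f(z)\|\ge2c_b=d(y,z)/D.\qquad∎$$

## 5. Proof of Theorem B

We use iterated weak\* limits, as in [K2]. Write $[\mathbb N]^r$ for the set of $r$-element subsets of $\mathbb N$. For a bounded family $u=(u_s)_{s\in[\mathbb N]^r}$ in a Banach space $Y$, put
$$(\partial u)_s=w^*\text{-}\lim_{i,\mathcal U}u_{s\cup\{i\}}\in Y^{**}\quad(s\in[\mathbb N]^{r-1}),\qquad u_\infty=\partial^ru\in Y^{(2r)}.$$
For a bounded family $v=(v_t)_{t\in[\mathbb N]^m}$ in $Y^*$, take the first weak\* limit in $Y^*$ itself and then apply $\partial^{m-1}$. Call the result $v^\infty\in Y^{(2m-1)}$. These operations are linear and contractive, and they depend only on the index sets with large minimum.

If $m\in\{r,r+1\}$, then $u_\infty$ and $v^\infty$ lie in consecutive duals. By the definitions, their pairing is an iterated ultralimit of $\langle v_t,u_s\rangle$. The innermost limit is in the last entry of $t$, the next is in the last entry of $s$, and so on alternately. Hence any lower bound for $\langle v_t,u_s\rangle$ that holds for all interlacing pairs ending with an entry of $t$ passes to this pairing.

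In both cases below, suppose that $X^{(n)}$ is separable and that $f:\Gamma_n\to X$ satisfies
$$d(x,y)\le\|f(x)-f(y)\|\le L\,d(x,y),\qquad\eta:=n+1-L>0.$$

### The case $n=2r$

This case refines Kalton's argument by a symmetric choice of points, like that in [S]. Let $\Gamma_n$ be the set of integer vectors in $c_0$ of norm at most $n+1$. For $\varepsilon\in\{\pm1\}^{\mathbb N}$, let $\varepsilon|k=(\varepsilon_1,\dots,\varepsilon_k,0,\dots)$. Put
$$x_s^\varepsilon=2\sum_{j=1}^r\varepsilon|s_j\quad(s\in[\mathbb N]^r),\qquad\xi^\varepsilon=\big(f(x^\varepsilon_s)\big)_\infty\in X^{(n)}.$$

Let $\varepsilon\ne\varepsilon'$, and fix a coordinate $t_0$ at which they differ. For $t=\{t_1<\dots<t_r\}$ with $t_1>t_0$, put
$$y_t^\varepsilon=2\sum_{j=0}^{r-1}\varepsilon|t_j+\varepsilon|t_r,$$
and define $y_t^{\varepsilon'}$ likewise. Then $\|y_t^\varepsilon-y_t^{\varepsilon'}\|=2(n+1)$. Choose a norm-one functional $v_t$ that norms $f(y_t^\varepsilon)-f(y_t^{\varepsilon'})$.

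If $t_0<s_1<t_1<\dots<s_r<t_r$, then $\|x^\varepsilon_s-y^\varepsilon_t\|=\|x^{\varepsilon'}_s-y^{\varepsilon'}_t\|=1$. Therefore
$$\langle v_t,f(x_s^\varepsilon)-f(x_s^{\varepsilon'})\rangle\ge2(n+1)-2L=2\eta.$$
Passing to the limit gives $\|\xi^\varepsilon-\xi^{\varepsilon'}\|\ge2\eta$. So $X^{(n)}$ contains an uncountable separated set, a contradiction.

### The case $n=2r+1$

Define a bipartite graph with two kinds of vertices.

* *Left vertices* are pairs $(s,w)$, where $s=\{s_0<\dots<s_r\}\subset\mathbb N$ and $w\in\{\pm1\}^{s_r}$.
* *Right vertices* are triples $(t,w',\theta)$, where $t=\{t_0<\dots<t_r\}\subset\mathbb N$, $w'\in\{\pm1\}^{t_r}$ and $\theta=\pm1$.

Join these vertices if $(s,t)$ is a plegma pair, that is, $s_0<t_0<\dots<s_r<t_r$, and
$$w(s_0)=\theta w'(s_0),\qquad w(i)=w'(i)\quad(i\le s_r,\ i\ne s_0).$$
Let $\Gamma_n$ be the vertex set, with the graph distance truncated at $2n+2$. Changing the sign of $w(s_0)$ at left vertices and of $\theta$ at right vertices defines an involutive automorphism $p\mapsto\bar p$.

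**Claim.** $d(p,\bar p)=2n+2$ for every right vertex $p$.

*Proof.* Otherwise there is a path from $p$ to $\bar p$ of length at most $2n$. Its underlying subsets of $\mathbb N$ form a closed walk. Let $k$ be the largest value of $s_0$ among the left vertices of the path.

Starting from a left set with $s_0=k$, we reach any set on the closed walk in $j\le n=2r+1$ steps. The plegma inequalities $s_i<t_i<s_{i+1}$ show that the entry of index $\lfloor j/2\rfloor$ of that set is at least $k$. This is the plegma path estimate of [AKT]. Thus every sign word on the path has length at least $k$.

Assign $\prod_{i\le k}w(i)$ to each left vertex of the path, and $\theta\prod_{i\le k}w'(i)$ to each right vertex. Since $s_0\le k\le s_r$ at every left vertex, adjacent vertices receive the same sign. But $p$ and $\bar p$ receive opposite signs, a contradiction. ∎

Put $g(p)=(f(p)-f(\bar p))/2$. This map is bounded and $L$-Lipschitz, and $g(\bar p)=-g(p)$. By the Claim, $\|g(p)\|\ge n+1$ at right vertices.

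Give $\Omega=\{\pm1\}^{\mathbb N}$ the uniform product probability, and let $Y=L_2(\Omega;X)$. Separable duals have the Radon–Nikodým property, so $Y^{(j)}=L_2(\Omega;X^{(j)})$ for $j\le n$ [DU, Theorem IV.1.1].

On each of these spaces, let $R_k$ be the operator induced by flipping the $k$-th coordinate of $\Omega$. The adjoint of $R_k$ is again $R_k$. Also $R_k\to I$ strongly, because functions of finitely many coordinates are dense.

Define elements of $Y$ by
$$x_s(\varepsilon)=g(s,(\varepsilon_i)_{i\le s_r}),\qquad y_t(\varepsilon)=g(t,(\varepsilon_i)_{i\le t_r},1).$$
Then $R_{s_0}x_s=-x_s$ and $\|y_t\|\ge n+1$. For each plegma pair $(s,t)$ we have $\|x_s-y_t\|\le L$. If $v_t\in Y^*$ is a norm-one functional norming $y_t$, then $\langle v_t,x_s\rangle\ge\eta$ for all such pairs.

Fix $s_0=k$ and take the iterated limit of $x_s$ in the other $r$ entries. This gives a bounded sequence $(\xi_k)$ in $Y^{(n-1)}$ with $R_k\xi_k=-\xi_k$. The element $v^\infty\in Y^{(n)}$ satisfies $\langle v^\infty,\xi_k\rangle\ge\eta$ for all $k$. Hence
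$$2\eta\le\langle v^\infty-R_kv^\infty,\xi_k\rangle\longrightarrow0,$$
a contradiction. This proves Theorem B. ∎

## 6. Proof of Theorem C

Let $X$ be separable and reflexive. Throughout, $(x_i)$ and $(y_j)$ denote bounded sequences, with weak limits $u$ and $v$ along the given ultrafilters.

Call a stable function $e:X\times X\to\mathbb R$ *admissible* if we always have
$$e(x,y)\le\|x-y\|\qquad\text{and}\qquad\lim_i\lim_je(x_i,y_j)\ge\lim_i\|x_i\|-\|v\|.$$

Choose $Jx\in X^*$ with $\|Jx\|\le1$ and $\langle Jx,x\rangle=\|x\|$. By reflexivity, both iterated limits of $\langle Jx_i,y_j\rangle$ equal $\langle\phi,v\rangle$, where $\phi$ is the weak limit of $(Jx_i)$. Hence
$$e(x,y)=\min\{\langle Jx,x-y\rangle_+,\ \|x\|\}\tag{7}$$
is admissible.

Fix a dense sequence $(a_k)$ in $X$. For an admissible $e$, define
$$L_N(x,y)=\max_{k\le N}\max\{e(x-a_k,y-a_k),\ e(y-a_k,x-a_k)\},$$
$$U_N(x,y)=\min_{k\le N}\big(\|x-a_k\|+\|y-a_k\|\big),\qquad h=\sup_N\min\{3L_N,U_N\}.$$

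**Lemma 4.** The function $h$ is symmetric and stable, and $\|x-y\|\le h(x,y)\le3\|x-y\|$.

*Proof.* The functions $L_N$ and $U_N$ are symmetric and stable. The first increases with $N$, the second decreases, and $L_N\le\|x-y\|\le U_N$.

Fix sequences and ultrafilters, and let $\lambda_N$ and $\mu_N$ be the iterated limits of $L_N$ and $U_N$. Put
$$P=\lim_i\|x_i-v\|,\qquad Q=\lim_j\|y_j-u\|.$$
Admissibility, with $a_k$ close to $v$ or to $u$, gives
$$\sup_N\lambda_N\ge\max\{P,Q\}.\tag{8}$$
Weak lower semicontinuity of the norm gives $\|u-v\|\le P$. Taking $a_k$ close to $v$, we obtain
$$\inf_N\mu_N\le P+\lim_j\|y_j-v\|\le P+Q+\|u-v\|\le3\sup_N\lambda_N.\tag{9}$$

The function $h_N=\max_{m\le N}\min\{3L_m,U_m\}$ is stable. We have $h\le\max\{h_N,U_N\}$ and $h_N\ge\min\{3L_N,U_N\}$, so
$$0\le h-h_N\le(U_N-3L_N)_+.$$
The two iterated limits of $h$ therefore differ by at most $(\mu_N-3\lambda_N)_+$. This tends to $0$ by (9). Thus $h$ is stable.

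Applied to constant sequences, (8) gives $L_N(x,y)\to\|x-y\|$. The stated bounds on $h$ follow. ∎

It remains to turn $h$ into a metric by composing it with a concave function. For groups, this device appears in [BBF].

**Proof of part 1.** Use (7), and put
$$\rho(x,y)=\log(1+h(x,y))+(\log3)\,1_{x\ne y}.$$
By Lemma 4, $h(x,z)\le3h(x,y)+3h(y,z)$. Hence
$$1+h(x,z)\le3(1+h(x,y))(1+h(y,z)).$$
This gives the triangle inequality for distinct $x,y,z$, and the other cases are trivial.

The bounds on $\rho$ follow from Lemma 4. In particular, $\rho$ and the norm have the same bounded sets. The function $1_{x\ne y}$ is stable, since either iterated limit vanishes exactly when both sequences are almost everywhere equal to the same point. So $\rho$ is a stable metric.

**Proof of part 2.** We first find an equivalent norm, an admissible $e$, and constants $C$ and $0<\theta\le1$ with this property: moving either argument of $e(x,y)$ by a vector of norm $\delta$ changes its value by at most
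$$C\big(\delta+\delta^\theta\|x-y\|^{1-\theta}\big).\tag{10}$$

Suppose that $X$ has an unconditional basis. Renorm it so that the basis is $1$-unconditional. With coordinatewise lattice operations, put
$$e(x,y)=\|x\|-\big\|\,|x|\wedge|y|\,\big\|.$$
This function is at most $\|x-y\|$ and is $2$-Lipschitz in each variable. For fixed $x$, the map $y\mapsto|x|\wedge|y|$ is weak-to-norm continuous, since its tails are dominated by those of $|x|$. So both iterated limits of $e(x_i,y_j)$ equal $\lim_i\|x_i\|-\|\,|u|\wedge|v|\,\|$. Thus $e$ is admissible.

Suppose instead that $X$ is superreflexive. By Pisier's theorem [P], it has an equivalent norm whose modulus of smoothness has power type $1+\gamma$ for some $\gamma>0$. Its duality map is then $\gamma$-Hölder on the unit sphere [DGZ, §IV.5]. So, for $x\ne0$,
$$\|Jx-Jx'\|\le C_0\big(\|x-x'\|/\|x\|\big)^\gamma.$$
The function (7) is $1$-Lipschitz in $y$ and lies between $0$ and $\|x\|$. Moving $x$ by a vector of norm $\delta$ changes it by at most
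$$\delta+\min\big\{\|x\|,\ C_0(\delta/\|x\|)^\gamma\|x-y\|\big\},$$
where the minimum is read as $0$ if $x=0$. The inequality $\min\{s,t\}\le s^\theta t^{1-\theta}$ with $\theta=\gamma/(1+\gamma)$ gives (10).

In both cases, the estimate (10) survives simultaneous translation of the arguments, minima and suprema. It therefore holds for $h$, with a larger constant. By Lemma 4 there is $C_1$ such that, whenever $0<b=h(y,z)\le a=h(x,y)$,
$$h(x,z)\le a\big(1+C_1(b/a)^\theta\big).$$
Take $\alpha=\min\{\theta,1/C_1\}$. Then
$$h(x,z)^\alpha\le a^\alpha\big(1+\alpha C_1(b/a)^\theta\big)\le a^\alpha+b^\alpha.$$
By symmetry, $h^\alpha$ satisfies the triangle inequality. By Lemma 4 it is a stable metric, bi-Lipschitz equivalent to $\|x-y\|^\alpha$. ∎

## References

[A] I. Aharoni, Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$, *Israel J. Math.* 19 (1974).

[AKT] S. A. Argyros, V. Kanellopoulos, K. Tyros, Higher order spreading models, *Fund. Math.* 221 (2013).

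[BBF] I. Ben Yaacov, A. Berenstein, S. Ferri, Reflexive representability and stable metrics, *Math. Z.* 267 (2011).

[BLPP] B. M. Braga, G. Lancien, C. Petitjean, A. Procházka, On Kalton's interlaced graphs and nonlinear embeddings into dual Banach spaces, arXiv:1909.12132.

[BS] B. M. Braga, A. Swift, Coarse embeddings into superstable spaces, arXiv:1704.04468.

[BSZ] F. Baudier, Th. Schlumprecht, A. Zsák, On stability of metric spaces and Kalton's property $Q$, arXiv:2309.11391.

[DFJP] W. J. Davis, T. Figiel, W. B. Johnson, A. Pełczyński, Factoring weakly compact operators, *J. Funct. Anal.* 17 (1974).

[DGZ] R. Deville, G. Godefroy, V. Zizler, *Smoothness and Renormings in Banach Spaces*, Longman, 1993.

[DU] J. Diestel, J. J. Uhl, *Vector Measures*, Amer. Math. Soc., 1977.

[H] S. Heinrich, Closed operator ideals and interpolation, *J. Funct. Anal.* 35 (1980).

[K2] N. J. Kalton, Coarse and uniform embeddings into reflexive spaces, *Q. J. Math.* 58 (2007).

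[K3] N. J. Kalton, Extending Lipschitz maps into $C(K)$-spaces, *Israel J. Math.* 162 (2007).

[KL] N. J. Kalton, G. Lancien, Best constants for Lipschitz embeddings of metric spaces into $c_0$, *Fund. Math.* 199 (2008).

[P] G. Pisier, Martingales with values in uniformly convex spaces, *Israel J. Math.* 20 (1975).

[PS] A. Procházka, L. Sánchez-González, Low distortion embeddings into Asplund Banach spaces, arXiv:1311.4584.

[R] Y. Raynaud, Espaces de Banach superstables, distances stables et homéomorphismes uniformes, *Israel J. Math.* 44 (1983).

[S] B. Sarı, A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space, arXiv:2608.04117.
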